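\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{The Ornstein--Zernike law of critical scattering is exact\\ for Ising ferromagnets above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that near the critical point of the nearest-neighbour Ising model in any dimension $d\ge5$ the equation of state is asymptotically the Landau cubic and, off the coexistence line, the structure factor is asymptotically the Ornstein--Zernike Lorentzian. No expansion and no small parameter are used.
\end{abstract}

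Ornstein and Zernike~\cite{OZ} devised their theory in order to explain critical opalescence. Its central prediction concerns the structure factor, that is, the Fourier transform of the truncated pair correlation function. Close to the critical point it should take the form
\begin{equation}\label{eq:OZ}
\hat G(q)\simeq\frac{1}{\chi^{-1}+D|q|^2},
\end{equation}
where $\chi$ is the compressibility, or susceptibility, and $D$ stays finite and positive. One arrives at \eqref{eq:OZ} by writing $\hat G=1/(1-\hat C)$ and postulating that the direct correlation function $C$ keeps a microscopic range while the correlation length diverges. Together with the van der Waals--Landau equation of state
\begin{equation}\label{eq:Landau}
h\simeq\kappa(\beta_c-\beta)M+\lambda M^3,
\end{equation}
which determines $\chi$, this is the classical theory of the critical point. It is expected to be exact above four dimensions, though not in two or three~\cite{Fisher}.

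The nonperturbative OZ theory of Campanino, Ioffe and Velenik~\cite{CIV1,CIV2}, extended to nonzero fields in~\cite{Ott}, gives sharp asymptotics at fixed noncritical parameters. Its estimates are not uniform as the critical point is approached, so it does not yield \eqref{eq:OZ}. Uniform results have been obtained for planar random-cluster models~\cite{DM} and, by lace expansion, for self-avoiding walk and percolation in high dimensions~\cite{LS}. For the Ising model in $d\ge5$ the classical power laws for $\chi(\beta,0)$, for $M$ and for the critical two-point function are known up to multiplicative constants~\cite{Ai,ABF,AF,DCP}; see also~\cite{Pa2} for the near-critical correlation length. The amplitude of $\chi$ at $h=0$, $\beta\uparrow\beta_c$ was shown to exist in~\cite{Pa1}. The lace expansion~\cite{Sakai} gives sharp asymptotics at the critical point, but requires a large dimension or a long interaction range.

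In this Letter we prove both \eqref{eq:OZ} and \eqref{eq:Landau} for the nearest-neighbour model on $\mathbb Z^d$, $d\ge5$, on both sides of the critical temperature. The formal Hamiltonian, with the temperature absorbed, is
\[
-\beta\sum_{\{x,y\}:\,|x-y|=1}\sigma_x\sigma_y-\sum_xh_x\sigma_x,\qquad h_x\ge0 .
\]
We write $\la\cdot\ra$ for the infinite-volume limit with free boundary conditions, $M_x=\la\sigma_x\ra$ and $t=\beta_c-\beta$. For a constant field $h>0$ put
\[
M=M_0,\qquad G_{\beta,h}(x)=\la\sigma_0;\sigma_x\ra,\qquad \hat G_{\beta,h}(q)=\sum_xe^{iq\cdot x}G_{\beta,h}(x),\qquad \chi=\hat G_{\beta,h}(0).
\]
At $h=0$ these are defined by letting $h\downarrow0$. For $\beta\le\beta_c$ we abbreviate $G_\beta=G_{\beta,0}$ and $G_c=G_{\beta_c}$. As in~\cite{CIV1}, $\mathbf K_\beta$ is the set of $\theta\in\mathbb R^d$ for which $\chi^\theta(\beta)=\sum_xe^{\theta\cdot x}G_\beta(x)$ is finite. Its support function is the inverse correlation length $\xi_\beta$.

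\begin{thm}\label{thm}
Let $d\ge5$. There are constants $\kappa,\lambda,D>0$, depending only on $d$, such that the following hold as $(\beta,h)\to(\beta_c,0)$ with $h\ge0$.

\smallskip\noindent
{\rm(a)} The magnetization satisfies
\[
h=\kappa tM+\lambda M^3+o(|t|M+M^3).
\]
{\rm(b)} For every $K<\infty$, uniformly in $h\ge K^{-1}\max(-t,0)^{3/2}$ and $|q|^2\le K(|t|+M^2)$,
\[
\hat G_{\beta,h}(q)=\frac{1+o(1)}{\kappa t+3\lambda M^2+D|q|^2}.
\]
{\rm(c)} At $h=0$, $\beta\uparrow\beta_c$, the set $t^{-1/2}\mathbf K_\beta$ converges to the Euclidean ball of radius $\sqrt{\kappa/D}$. Equivalently, $\xi_\beta(n)=\sqrt{\kappa t/D}\,(1+o(1))$ uniformly in $n\in\mathbb S^{d-1}$.
\end{thm}

In particular $M(\beta_c,h)\sim(h/\lambda)^{1/3}$, and the spontaneous magnetization is asymptotic to $\sqrt{\kappa|t|/\lambda}$. By (b), the rescaled pair correlation converges weakly to the Green function of a massive Laplacian.

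The theorem has three limitations. It does not cover the marginal dimension $d=4$. Part (b) excludes the coexistence line itself. At distances much larger than the correlation length we obtain only the rate (c), not the prefactor.

The proof uses five known properties of the model. Below, $a\lesssim b$ means $a\le Cb$ with $C$ depending only on $d$ and on objects held fixed, $a\asymp b$ means $a\lesssim b\lesssim a$, and $B_r=\{x:|x|\le r\}$. The parameters are always close to $(\beta_c,0)$.

\begin{itemize}
\item \textbf{Mean-field bounds.} For $d\ge5$ and $t>0$, by~\cite{DCP,Ai,ABF,AF},
\begin{equation}\label{eq:MF}
\begin{gathered}
G_c(x)\asymp(1+|x|)^{2-d},\qquad G_\beta(x)\lesssim(1+|x|)^{2-d}e^{-c\sqrt t|x|},\\
\chi(\beta,0)\asymp t^{-1},\qquad M(\beta_c,h)\asymp h^{1/3}.
\end{gathered}
\end{equation}
In particular $\sum_xG_c(x)^2<\infty$, and the Gibbs state at $(\beta_c,0)$ is unique.

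\item \textbf{Correlation inequalities.} We use Griffiths' inequalities, and the GHS inequality: in nonnegative fields $M_x$ is concave along nonnegative directions, and $\la\sigma_x;\sigma_y\ra$ is nonincreasing. In zero field and for arbitrary couplings $J\ge0$, let $G_J$ be the two-point function and $u=-U_4$ minus the fourth cumulant. Then
\begin{gather}
\frac{\partial G_J(x,y)}{\partial J_{ww'}}=G_J(x,w)G_J(w',y)+G_J(x,w')G_J(w,y)-u(w,w',x,y),\label{eq:dG}\\
0\le u(x_1,\dots,x_4)\le2\sum_z\prod_iG_J(x_i,z),\label{eq:tree}\\
0\le\frac{\partial u(x_1,\dots,x_4)}{\partial J_{ww'}}\le\sum_i\big[G_J(x_i,w)\,u|_{x_i=w'}+G_J(x_i,w')\,u|_{x_i=w}\big].\label{eq:du}
\end{gather}
The first line is an identity. The second combines Lebowitz' inequality and the tree bound~\cite{Ai}. The lower bound in \eqref{eq:du} is Theorem~1 of~\cite{CJN}. The upper bound is Shlosman's inequality $U_6\ge0$~\cite{Shl}.

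\item \textbf{Lee--Yang analyticity.} When all fields have positive real part, $M_x$ is analytic in the fields and $\mathrm{Re}\,M_x\ge0$.

\item \textbf{Reflection positivity.} For a constant field, $\hat G_{\beta,h}(q)\lesssim|q|^{-2}$~\cite{FSS}. As a function of one coordinate,
\begin{equation}\label{eq:spec}
\hat G_{\beta,h}(q)=a+\int\frac{\mu(ds)}{2-2\cos q_i+s},
\end{equation}
where $a\ge0$ and the positive measure $\mu$ depend on the other coordinates. If $G_{\beta,h}$ decays at exponential rate at least $c$, then $\mu$ is carried by $[c^2,\infty)$. For $h=0$ and $\beta<\beta_c$, the function $z_\beta(k)=(2-2\cos k)\hat G_\beta(ke_1)$ is nondecreasing on $[0,\pi]$, and for small $q$
\begin{equation}\label{eq:sand}
\hat G_\beta(\|q\|_1e_1)-C\le\hat G_\beta(q)\le\hat G_\beta(\|q\|_\infty e_1);
\end{equation}
see~\cite[Proposition~5.4 and Corollary~5.5]{ADC}.

\item \textbf{Random currents.} Represent the fields by edges to a ghost vertex $\gh$, with $\sigma_\gh=1$. Let $Z^{A}$ be $\la\sigma_A\ra$ times the joint law of two independent currents with sources $A$ and $\emptyset$; the ghost is added to $A$ when $|A|$ is odd. Write $\PP=Z^\emptyset$, with expectation $\EE$. Connections refer to the sum of the two currents, and $\GG$ is the set of sites connected to $\gh$. The switching lemma~\cite{Ai} and~\cite[Proposition~A.3]{ADC} give
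\begin{align}
Z^A[x\leftrightarrow y]&=\la\sigma_A\sigma_x\sigma_y\ra\la\sigma_x\sigma_y\ra,\label{eq:sw}\\
Z^{\{x\}\triangle\{y\}}[v\leftrightarrow x,\,v'\leftrightarrow x]&\le\la\sigma_x\sigma_v\ra\la\sigma_v\sigma_{v'}\ra\la\sigma_{v'}\sigma_y\ra+(v\rightleftarrows v').\label{eq:kac}
\end{align}
Both hold on any ferromagnetic graph, so $x$ and $y$ may be the ghost. In particular $\PP[x\in\GG]=M_x^2$. Given a union of clusters, the currents on the rest of the graph are again independent currents. Hence
\begin{equation}\label{eq:cov}
\la\sigma_a;\sigma_b\ra=\EE\,G_{\setminus\GG}(a,b)\qquad(a\ne b),
\end{equation}
where $G_{\setminus S}$ is the zero-field two-point function after all edges meeting $S$ have been deleted. We also need the Simon--Lieb inequality in the following form (compare~\cite{DMPS}): for $J\le J'$,
\begin{equation}\label{eq:SL}
0\le G_{J'}(a,b)-G_J(a,b)\le\sum_{(w,w')}(J'_{ww'}-J_{ww'})\,G_J(a,w)\,G_{J'}(w',b).
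\end{equation}
To see it, split each edge into a $J$-edge and an extra edge. By switching, the difference is the weight of those pairs, made of a $J'$-current with sources $a,b$ and a sourceless $J$-current, in which $J$-edges do not join $a$ to $b$. An extra edge $ww'$ with odd current then leaves the $J$-cluster of $a$. Lower its current by one and switch along a path from $a$ to $w$.
\end{itemize}

These formulas are derived in finite boxes. When the fields are bounded below by a positive constant, the size of a cluster avoiding $\gh$ has exponential tails, uniformly in the box. They therefore pass to infinite volume, as they do for $h=0$, $\beta<\beta_c$.

\head{Mean-field coupling.}
It helps to see first why \eqref{eq:OZ} and \eqref{eq:Landau} would follow if the energy density at $x$ were exactly $\frac\kappa2M_x^2$ plus a function of $\beta$, as for a weak coupling of very long range. The pressure would obey a Hamilton--Jacobi equation with straight characteristics $h=h_0+\kappa(t-t_0)M$. This mechanism underlies the mean-field bounds of~\cite{New,ABF}. Along a characteristic, both $M$ and $1/\hat G(q)-\kappa t$ are constant.

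Every characteristic runs into the region $t\gg M^2$, where the field is weak and correlations decay at a rate of order $\sqrt t$. Thus $1/\hat G(q)-\kappa t$ would be analytic in arbitrarily wide strips, and \eqref{eq:spec} would force it to be a quadratic polynomial. Its value at $q=0$ could be computed to first order in $M^2$. We now show that the hypothesis on the energy density is asymptotically true, and then carry out this argument.

\head{Ising model: a single line.}
Call a sequence of parameters \emph{admissible} if $\beta\to\beta_c$, all $h_x>0$, $\sup_xh_x\lesssim\inf_xh_x\to0$, and $\sup_xh_{x+z}/h_x\to1$ for each fixed $z$. We say that a quantity \emph{converges} if it has a limit along every admissible sequence and the limit does not depend on the sequence. Translates of admissible sequences are admissible, so such convergence is uniform in the base point.

By Griffiths' inequality and uniqueness at the critical point, local expectations converge to their critical values. By concavity, $h'\le(1+\delta)h$ implies $M_x(h')\le(1+\delta)M_x(h)$. Applied to translates of $h$, this gives
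\[
M_x/M_0\to1\quad\text{for each }x,\qquad \sup_xM_x\lesssim M_0 .
\]

The multiscale second-moment argument in the next lemma is adapted from the mixing theorems of~\cite{ADC,Pa1}.

\begin{lem}\label{lem:one}
For every finite set $A$ of odd cardinality, $\la\sigma_A\ra/M_0$ converges.
\end{lem}

\begin{proof}
Fix a box $B$ containing $A$ and $0$. Griffiths' inequality gives $\la\sigma_A\ra\asymp M_0$. Let $\EE^A$ denote expectation under $Z^A/\la\sigma_A\ra$, and write $\EE^0$ when $A=\{0\}$. Given a large integer $k$, take radii $k\le r_1\ll\dots\ll r_k$ and shells $S_j=\{r_j\le|v|<2r_j\}$. Put
\[
w(v)=\Big(k\sum_{x\in S_j}G_c(x)\Big)^{-1}\ \text{ for }v\in S_j,\qquad N=\sum_vw(v)\mathbf 1_{v\in\GG},
\]
with $w=0$ off the shells. By \eqref{eq:sw} and \eqref{eq:kac}, $\EE^0N\to1$ and
\[
\limsup\EE^0N^2\le2\sum_{v,v'}w(v)w(v')\,G_c(v)\,G_c(v'-v).
\]
Consider the part of the sum with $v\in S_i$ and $v'\in S_j$. By \eqref{eq:MF} it is $O(k^{-2})$ if $i=j$. As the ratios of the radii grow, it tends to $k^{-2}$ if $i<j$ and to $0$ if $i>j$. We can thus fix the radii so that $\limsup\EE^0(N-1)^2\lesssim1/k$.

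To transfer this to $\EE^A$, call an edge \emph{inner} if both its ends lie in $B\cup\{\gh\}$, and \emph{outer} otherwise. Define $N^*\ge N$ like $N$, but counting the sites $v$ joined to $B\cup\{\gh\}$ by outer edges. A site counted in $N^*$ and not in $N$ is connected to some $a\in B$ but not to $\gh$. Its cluster contains an even subset $A'$ of $A$. Conditioning on that cluster, Griffiths' inequality and \eqref{eq:sw} give
\[
Z^A[v\leftrightarrow a,\ v\notin\GG]\le\sum_{A'}\la\sigma_{A\setminus A'}\ra\,\la\sigma_{A'}\sigma_v\sigma_a\ra\la\sigma_v\sigma_a\ra .
\]
The first factor is $O(M_0)$. The other two have limits $O(G_c(v))$, because Griffiths' inequality gives $\la\sigma_X\sigma_v\ra\le\la\sigma_0\sigma_v\ra/\la\sigma_X\sigma_0\ra$ for odd $X\subset B$. Hence $\limsup\EE^A(N^*-N)\lesssim r_1^{2-d}\le1/k$, and the same holds for $\EE^0$.

The variable $N^*$ depends only on the outer currents. Summing over the inner ones, the sources $A$ enter only through a factor $\la\sigma_A\sigma_X\ra_B$, where $X\subset B$ is determined by the first outer current. By Griffiths' inequality this factor is at most $\la\sigma_0\sigma_X\ra_B/\la\sigma_A\sigma_0\ra_B$. The law of the outer currents under $\EE^A$ therefore has a bounded density with respect to their law under $\EE^0$. It follows that $\limsup\EE^A|N-1|\lesssim k^{-1/2}$.

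Finally, by \eqref{eq:sw},
\[
\EE^AN=\frac{M_0}{\la\sigma_A\ra}\Big(\sum_vw(v)\la\sigma_A\sigma_v\ra_{\beta_c,0}+o(1)\Big).
\]
So all limit points of $\la\sigma_A\ra/M_0$, along all admissible sequences, lie within $O(k^{-1/2})$ of one number. Let $k\to\infty$.
\end{proof}

\head{The ghost cluster and the energy density.}
A prime will denote the model in which finitely many couplings have been multiplied by fixed factors in $[0,1]$. The normalization $M_0$ always refers to the unmodified model.

\begin{lem}\label{lem:hit}
If $f$ is a function of $\GG\cap B_r$ which vanishes on the empty set, then $\EE'f/M_0^2$ converges.
\end{lem}

\begin{proof}
Such an $f$ is a linear combination of indicators of events $\{\GG\cap X\ne\emptyset\}$. Adding the points of $X$ one at a time, it suffices to treat the events $\{v\in\GG,\ \GG\cap X=\emptyset\}$. Condition on the union $\mathcal C(X)$ of the clusters of $X$. Then
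\begin{equation}\label{eq:hit}
\PP'[v\in\GG,\ \GG\cap X=\emptyset]=\sum_{S\not\ni v}\PP'[\mathcal C(X)=S]\,\big(M'_{v,\setminus S}\big)^2 .
\end{equation}
Here $S$ runs over finite subsets of $\mathbb Z^d$, and $M'_{v,\setminus S}$ is the magnetization at $v$ after deleting the edges meeting $S$.

The probability $\PP'[\mathcal C(X)=S]$ is an explicit weight, continuous in $\beta$ and the fields, times the square of a local expectation. It therefore converges to its value at $(\beta_c,0)$. These limits sum to one, since at the critical point the mean size of $\mathcal C(X)$ is at most $|X|\sum_xG_c(x)^2$, by \eqref{eq:sw}.

Next, $M'_{v,\setminus S}=\la\sigma_vF\ra/\la F\ra$ for a positive even local function $F$ that depends continuously on $\beta$. By Lemma~\ref{lem:one} the ratio $M'_{v,\setminus S}/M_0$ converges. It is bounded by $M_v/M_0$, uniformly in $S$. Hence \eqref{eq:hit}, divided by $M_0^2$, converges.
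\end{proof}

\begin{prop}\label{prop:energy}
{\rm(i)} For $a\ne b$, the ratio $\big(\la\sigma_a\sigma_b\ra'_{\beta,h}-\la\sigma_a\sigma_b\ra'_{\beta,0}\big)/M_0^2$ converges along admissible sequences with $\beta\le\beta_c$.

{\rm(ii)} There are constants $e_c$, $C_0$ and $\kappa\ge0$ such that along every admissible sequence, uniformly in $x$,
\begin{equation}\label{eq:energy}
\sum_{i=1}^d\la\sigma_x\sigma_{x+e_i}\ra=e_c-C_0t+\frac\kappa2M_x^2+o(M_x^2+|t|).
\end{equation}
\end{prop}

\begin{proof}
(i) By \eqref{eq:cov} the numerator equals $M'_aM'_b-\EE'[G'-G'_{\setminus\GG}](a,b)$, where $G'$ is the zero-field two-point function. The ratio $M'_aM'_b/M_0^2$ converges by Lemma~\ref{lem:one}. By \eqref{eq:SL}, replacing $\GG$ with $\GG\cap B_r$ changes the expectation by at most a constant times
\[
\sum_{w\notin B_r}M_w^2\,G_c(w-a)\,G_c(w-b)\lesssim M_0^2\,r^{4-d}.
\]
After this replacement Lemma~\ref{lem:hit} applies, since each of the finitely many values $G'_{\setminus S}(a,b)$, $S\subset B_r$, converges. Let $r\to\infty$.

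(ii) Let $a,b$ be neighbours, and indicate the coupling in $G_{\setminus S}$ by a superscript. The argument just given shows, for either sign of $t$, that
\[
M_aM_b+\EE\,G^{\beta_c}_{\setminus\GG}(a,b)=G_c(b-a)+\Big(\frac{\kappa}{2d}+o(1)\Big)M_0^2
\]
for a constant $\kappa$. Taking $\beta=\beta_c$, Griffiths' inequality shows that $\kappa\ge0$. It remains to compare $\EE\,G^\beta_{\setminus\GG}$ with $\EE\,G^{\beta_c}_{\setminus\GG}$.

Let $G^{(r)}$ refer to couplings $\beta$ in $B_r$ and $\beta_c$ elsewhere. For fixed $r$ and small $|t|$ we have $G^{(r)}(a,w)\le2G_c(w-a)$ for all $w$. Indeed, the density of this model with respect to the critical one is an even local function equal to $1+O(t)$, and the bound on $\la\sigma_X\sigma_v\ra$ used in Lemma~\ref{lem:one} applies.

If $t\ge0$, then \eqref{eq:SL} gives $|G^\beta_{\setminus S}-G^{(r)}_{\setminus S}|(a,b)\lesssim|t|r^{4-d}$ for every $S$. If $t<0$, then \eqref{eq:SL} and \eqref{eq:cov} give
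\[
0\le\EE\big[G^\beta_{\setminus\GG}-G^{(r)}_{\setminus\GG}\big](a,b)\lesssim|t|\sum_{|w|\ge r-1}G_c(w-a)\la\sigma_w;\sigma_b\ra\lesssim|t|\,r^{(4-d)/2}.
\]
The last step is Cauchy--Schwarz. By GHS, $\la\sigma_w;\sigma_b\ra$ is at most its value in the constant field $\inf_xh_x$, whose $\ell^2$ norm is bounded by the infrared bound. The constants in these estimates do not depend on $r$.

Finally, uniformly in $S$,
\[
\big[G^{(r)}_{\setminus S}-G^{\beta_c}_{\setminus S}\big](a,b)=-t\sum_{ww'}\la\sigma_w\sigma_{w'};\sigma_a\sigma_b\ra_{\beta_c,0,\setminus S}+O_r(t^2),
\]
the sum being over the undeleted edges of $B_r$. The set $\GG$ avoids any fixed box with probability tending to one. So, for $S=\GG$, the expectation of this sum converges to its value for $S=\emptyset$. That value has a finite limit as $r\to\infty$, by \eqref{eq:dG}. Summing over the $d$ directions gives \eqref{eq:energy}.
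\end{proof}

\head{Weak fields.}
Here $\beta<\beta_c$, the field is constant, and $\chi_0=\chi(\beta,0)$. By \eqref{eq:cov} and \eqref{eq:SL}, $G_\beta-G_{\beta,h}$ is nonnegative and its sum is $O(M^2\chi_0^2)$. Thus
\begin{equation}\label{eq:weak}
|\hat G_{\beta,0}(q)-\hat G_{\beta,h}(q)|\le\chi_0-\chi(\beta,h)\lesssim M^2/t^2 .
\end{equation}
We need the constant in this bound.

\begin{prop}\label{prop:lambda}
There is $\lambda\ge0$ such that $(\chi_0-\chi(\beta,h))/(M^2\chi_0^2)\to3\lambda$ whenever $t\downarrow0$, $h>0$ and $M^2/t\to0$.
\end{prop}

\begin{proof}
For $S\not\ni0$ define
\[
F(S)=\chi_0^{-2}\sum_{x,y}\big[G_{\setminus S}-G_{\setminus(S\cup\{0\})}\big](x,y).
\]
Let $\GG_s$ be obtained from $\GG$ by keeping each site independently with probability $s$. Apply Russo's formula to $\EE\,G_{\setminus\GG_s}(0,y)$, which is legitimate because the influences are summable by \eqref{eq:SL}. Sum over $y$ and use translation invariance. With \eqref{eq:cov} this gives
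\begin{equation}\label{eq:russo}
\chi_0-\chi(\beta,h)=M^2+\chi_0^2\int_0^1\EE\big[\mathbf 1_{0\in\GG}\,F(\GG_s\setminus\{0\})\big]\,ds,
\end{equation}
where $M^2$ is the diagonal term.

Now switch off the edges at the origin gradually. This writes $F(S)$ as $\beta$ times an integral over $[0,1]$ of a sum, over the undeleted edges $ab$ at the origin, of
\[
I=\chi_0^{-2}\sum_{x,y}\la\sigma_a\sigma_b;\sigma_x\sigma_y\ra'=\chi_0^{-2}\Big(2\sum_xG'(a,x)\sum_yG'(b,y)-\sum_{x,y}u'(a,b,x,y)\Big).
\]
Here the edges meeting $S$ are deleted and those at the origin are weakened. Note that $0\le I\le2$.

Suppose that $S$ is finite. Then $I/2$ is the limit as $h\downarrow0$, at fixed $\beta$, of the ratio in Proposition~\ref{prop:energy}(i). That proposition allows $h$ to tend to zero arbitrarily fast, so $I$ has a limit as $\beta\uparrow\beta_c$. By dominated convergence, so does $F(S)$.

For general $S$, differentiate $I$ in the coupling of a distant edge $ww'$. By \eqref{eq:tree},
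\[
\sum_{x,y}u'(w,b,x,y)\lesssim\chi_0^2,\qquad\sum_yu'(a,b,w,y)\lesssim\chi_0\,(G_c^2*G_\beta)(w).
\]
Together with \eqref{eq:dG} and \eqref{eq:du}, these give $|\partial I/\partial J_{ww'}|\lesssim\phi(w)$, where $\phi=G_\beta+G_c^2*G_\beta$. By \eqref{eq:MF}, $\phi(w)\lesssim(1+|w|)^{2-d}$ and $\sum_w\phi(w)\lesssim1/t$. Hence
\[
|F(S)-F(S\cap B_r)|\lesssim\sum_{w\in S\setminus B_r}\phi(w).
\]
By \eqref{eq:kac} with $x=y=\gh$, and by GHS,
\[
\PP[0\in\GG,\ w\in\GG]\le2M^2\big(G_c(w)+M^2\big).
\]
So restricting $\GG_s$ to $B_r$ changes the integral in \eqref{eq:russo} by $O\big(M^2(r^{4-d}+M^2/t)\big)$. After this restriction, the integral divided by $M^2$ converges by Lemma~\ref{lem:hit}. Let $r\to\infty$.
\end{proof}

\head{Transport equations.}
Take any sequence $\eta=\eta_n\to0$, and momenta $q_n$ with $q_n/\eta\to p$. For $\tau\in\mathbb R$ and $H>0$ set
\[
t=\tau\eta^2,\qquad h=H\eta^3,\qquad m_n(\tau,H)=M/\eta,\qquad g_n(\tau,H)=\eta^2\hat G_{\beta,h}(q_n).
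\]
The GHS inequality gives $\partial_\beta M\le2dM\partial_hM$. Integrating along straight lines,
\[
M(\beta+s,h)\le M\big(\beta,\,h+2ds\,M(\beta+s,h)\big)\qquad(s\ge0).
\]
With \eqref{eq:MF} and monotonicity in $\beta$, this bounds $m_n$ above and away from zero on compact subsets of $\mathbb R\times(0,\infty)$.

For each $n$, $G_{\beta,h}$ is summable, locally uniformly in $\beta$ and $h>0$. We may therefore assume that $q_n\in2\pi\mathbb Q^d\setminus\{0\}$. Consider the periodic fields
\[
h_x=\eta^3\big(H+\varepsilon\cos(q_n\cdot x)\big),\qquad|\varepsilon|<H,
\]
which are admissible. Let $P_n(\tau,H,\varepsilon)$ be $\eta^{-4}$ times the pressure, and let $Q_n$ be the spatial average of $M_x^2/\eta^2$. Integrating \eqref{eq:energy} in $\beta$ shows that
\begin{equation}\label{eq:HJ}
P_n(\tau_2,H,\varepsilon)-P_n(\tau_1,H,\varepsilon)+\frac\kappa2\int_{\tau_1}^{\tau_2}Q_n\,d\tau=c_n(\tau_1,\tau_2)+o(1),
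\end{equation}
where $c_n$ does not depend on $(H,\varepsilon)$.

By Lee--Yang analyticity and Harnack's inequality, the functions $M_x/\eta$ are analytic and locally bounded on the complex domain $\mathrm{Re}\,H>|\varepsilon|$. The bounds are uniform in $n$ and $x$, and locally uniform in $\tau$. The same is then true of $Q_n$ and of the gradient of $P_n$ in $(H,\varepsilon)$. By Vitali's theorem, \eqref{eq:HJ} may be differentiated in $H$ and $\varepsilon$. At $\varepsilon=0$,
\[
\partial_HP_n=m_n,\qquad\partial_\varepsilon^2P_n=\tfrac12g_n,\qquad Q_n=m_n^2,\qquad\partial_\varepsilon^2Q_n=g_n^2+m_n\partial_Hg_n .
\]
The resulting integral identities make $m_n$ and $g_n$ asymptotically equicontinuous in $\tau$. Along a subsequence they converge locally uniformly to $C^1$ functions $m,g$ which satisfy
\begin{equation}\label{eq:transport}
\partial_\tau m+\kappa m\,\partial_Hm=0,\qquad\partial_\tau g+\kappa m\,\partial_Hg=-\kappa g^2 .
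\end{equation}
We have $\kappa>0$. Otherwise $m$ would not depend on $\tau$, whereas $M\le h\chi_0$ gives $m\lesssim H/\tau$ for $\tau>0$.

Pass to a further subsequence along which this convergence holds for a countable dense set of momenta, containing $0$ and the given $p$. For $\tau>0$, GHS and \eqref{eq:MF} show that $\eta^2\hat G_{\beta,h}(\eta p)$ has gradient $O(\tau^{-3/2})$ in $p$. So for $\tau>0$ the limit $g(p;\tau,H)$ exists for all $p\in\mathbb R^d$. By \eqref{eq:weak} it also exists at $H=0$, and
\begin{equation}\label{eq:weak2}
|g(p;\tau,H)-g(p;\tau,0)|\lesssim m^2/\tau^2 .
\end{equation}

The characteristic issued from $(\tau_0,H_0)$ is the half-line $H=H_0+\kappa(\tau-\tau_0)m$, $\tau\ge\tau_0$. Along it $m$ is constant and $dg/d\tau=-\kappa g^2$. For large $\tau$, \eqref{eq:MF}, \eqref{eq:weak2} and the gradient bound give $g(p)\gtrsim1/\tau$ whenever $|p|\le c\sqrt\tau$. Hence $g$ is positive on the whole characteristic, and there
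\begin{equation}\label{eq:Phi}
1/g(p)=\Phi(p)+\kappa\tau,\qquad|\Phi(p)|\lesssim1+|p|^2,
\end{equation}
with $\Phi$ independent of $\tau$.

\head{The cubic.}
Let $\tau\to\infty$ along a characteristic. By Proposition~\ref{prop:lambda},
\[
1/g(0;\tau,H)-1/g(0;\tau,0)\to3\lambda m^2 .
\]
Therefore $\Phi(0)=a+3\lambda m^2$, where $a=\lim_{\tau\to\infty}\big(1/g(0;\tau,0)-\kappa\tau\big)$ is the same for all characteristics.

Since $g(0)=\partial_Hm$, on the line $\tau=0$ we have $dH/dm=a+3\lambda m^2$. There $H\asymp m^3$ by \eqref{eq:MF}. This forces $a=0$, $\lambda>0$ and $H=\lambda m^3$. Every point of $\mathbb R\times(0,\infty)$ lies on a characteristic that meets $\tau=0$. Consequently
\begin{equation}\label{eq:cubic}
H=\kappa\tau m+\lambda m^3\qquad\text{for all }\tau\in\mathbb R,\ H>0 .
\end{equation}

\head{The Lorentzian.}
Fix a characteristic, and all coordinates of $p$ except $p_i$. For $\tau>0$ the correlations decay at rate at least $c\eta\sqrt\tau$. By \eqref{eq:spec}, $g$ is then an analytic function of $p_i^2$ on $\mathbb C\setminus(-\infty,-c^2\tau]$. It has no zeros there, and its imaginary part is nonpositive in the upper half-plane.

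The function $\Phi$ in \eqref{eq:Phi} does not depend on $\tau$, and $\tau$ can be taken arbitrarily large. So $\Phi$ is an entire function of $p_i^2$, real on the real axis, with nonnegative imaginary part in the upper half-plane. Such a function is affine. Thus $\Phi$ is affine in each of $p_1^2,\dots,p_d^2$ separately. The growth bound in \eqref{eq:Phi} excludes products, and lattice symmetry gives
\begin{equation}\label{eq:lor}
g(p;\tau,H)=\frac1{\kappa\tau+3\lambda m^2+D|p|^2}.
\end{equation}
The infrared bound gives $D>0$. As $\tau\to\infty$ we have $\tau g(\sqrt\tau p;\tau,H)\to1/(\kappa+D|p|^2)$. By \eqref{eq:weak2} the limit is the same at $H=0$, so $D$ does not depend on the characteristic. Letting $H\downarrow0$ shows that \eqref{eq:lor} also holds for $\tau>0$, $H=0$, with $m=0$.

The constants $\kappa$ and $\lambda$ were defined without reference to a subsequence. To see that $D$ is also independent of it, let $z$ be a pointwise limit of the bounded monotone functions $z_\beta$ along one fixed sequence $\beta\uparrow\beta_c$, and put $Z=z(0+)$. By \eqref{eq:sand}, every distributional limit of $\eta^2\hat G_c(\eta p)$ lies between $Z/\|p\|_1^2$ and $Z/\|p\|_\infty^2$.

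On the other hand, \eqref{eq:SL} gives $0\le G_c(x)-G_\beta(x)\lesssim t(1+|x|)^{4-d}$. Hence $\eta^2\hat G_c(\eta p)$ and $\eta^2\hat G_\beta(\eta p)$ differ by $O(\tau)$ when tested against a Schwartz function. Letting $\tau\downarrow0$, the limit along our subsequence is $1/(D|p|^2)$. Taking $p$ close to an axis gives $D=1/Z$. All subsequential limits therefore coincide, and \eqref{eq:cubic} and \eqref{eq:lor} hold along the full sequence.

\head{The edge of the scaling region.}
We can now prove (a) and (b). Take any sequence $(\beta,h)\to(\beta_c,0)$ and set $\eta=|t|^{1/2}+h^{1/3}$. We may assume that $(t/\eta^2,h/\eta^3)\to(\tau,H)\ne(0,0)$ and, for (b), that $q/\eta\to p$.

If $H>0$, the two claims are \eqref{eq:cubic} and \eqref{eq:lor}.

If $H=0$ and $\tau>0$, then $M\le h\chi_0=o(\eta)$. Part (b) follows from \eqref{eq:weak} and the zero-field case of \eqref{eq:lor}. Part (a) follows from $h\chi(\beta,h)\le M\le h\chi_0$.

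There remains $H=0$, $\tau<0$, which concerns only (a). We must show that $M/\eta\to m_*(\tau)=\sqrt{\kappa|\tau|/\lambda}$. The upper bound follows from \eqref{eq:cubic} and monotonicity in $h$. For the lower bound it suffices to treat the spontaneous magnetization $m_n(\tau,0)$.

The estimate \eqref{eq:energy} is uniform over small constant fields $h>0$, so \eqref{eq:HJ} with $\varepsilon=0$ also holds in the limit $H\downarrow0$. Subtract that limit from \eqref{eq:HJ} at a fixed small $H$. Since $0\le P_n(\tau,H,0)-P_n(\tau,0,0)\lesssim H$, we obtain for $\delta>0$
\[
\int_\tau^{\tau+\delta}\big(m_n(\tau',H)^2-m_n(\tau',0)^2\big)\,d\tau'\le CH+o(1).
\]
The function $m_n(\cdot,0)$ is nonincreasing. Letting $n\to\infty$, then $H\to0$, then $\delta\to0$, gives $\liminf m_n(\tau,0)\ge m_*(\tau)$. The same monotonicity handles a varying $\tau_n\to\tau$. This proves (a) and (b).

\head{The correlation length.}
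Now $h=0$. Call $(\tau,R)$ \emph{good} if $\eta^2\chi^{\eta\theta}(\beta_c-\tau\eta^2)$ stays bounded as $\eta\to0$, for every $|\theta|<R$. By \eqref{eq:MF}, $(\tau,R)$ is good when $\tau\ge CR^2$.

Suppose that $(\tau,R)$ is good and $DR^2<\kappa\tau$. Then Vitali's theorem and (b) show that $\eta^2\chi^{\eta\theta}\to1/(\kappa\tau-D|\theta|^2)$ for $|\theta|<R$. Summing \eqref{eq:SL} against $e^{\theta\cdot x}$ in a finite box, and then removing the box, gives for $\beta'>\beta$ and $|\theta|\le1$
\[
\chi^\theta(\beta')\le\frac{\chi^\theta(\beta)}{1-C(\beta'-\beta)\chi^\theta(\beta)},
\]
provided the denominator is positive. Hence $(\tau-c(\kappa\tau-DR^2),R)$ is good as well, for a small constant $c>0$. By iteration and monotonicity in $\tau$, every pair with $DR^2<\kappa\tau$ is good. So $t^{-1/2}\mathbf K_\beta$ eventually contains any ball about the origin of radius less than $\sqrt{\kappa/D}$.

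Conversely, put $\eta=\sqrt t$ and suppose that $\eta\theta\in\mathbf K_\beta$, with $\theta$ bounded. Let $\varphi(x)=e^{\eta\theta\cdot x}$ and consider the measure $\nu=\sum_x\varphi(x)Z^{\{0\}\triangle\{x\}}$, of finite mass $\chi^{\eta\theta}$. Let $\Lambda$ be any box of side $1/\eta$, let $N$ be the number of its sites connected to $0$, and put $T=\sum_{v\in\Lambda}\varphi(v)G_\beta(v)$. Since $\varphi$ is constant on $\Lambda$ up to a bounded factor, \eqref{eq:sw} and \eqref{eq:kac} give
\[
\nu[N]=T\chi^{\eta\theta},\qquad\nu[N^2]\lesssim T\chi_0\,\chi^{\eta\theta}.
\]
By Cauchy--Schwarz, $T\lesssim\chi_0\lesssim\eta^{-2}$, uniformly in the position of $\Lambda$.

By (b), the measures $\eta^2\sum_xG_\beta(x)\delta_{\eta x}$ converge weakly to the Green function of $\kappa-D\Delta$. That function decays at rate exactly $\sqrt{\kappa/D}$ in every direction. The bound on $T$ therefore forces $|\theta|\le\sqrt{\kappa/D}+o(1)$. As $\mathbf K_\beta$ is convex and contains the origin, this proves (c) and completes the proof of Theorem~\ref{thm}.

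\end{document}
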